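# Exact Distance Oracles for Directed Graphs under Any Constant Number of Failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every constant $f$, every weighted directed graph on $n$ vertices has a data structure of size $o(n^4)$ that returns, in constant time, the exact distance between two vertices after any $f$ vertices or edges fail. For directed graphs, and for vertex failures even in undirected graphs, the best previous size with sublinear query time was about $n^f$. The main step is a restoration theorem for directed graphs: there is a set of $O(n^{2+\varepsilon})$ paths such that, after any $f$ failures, every distance is realized by concatenating constantly many of them.

## 1. Introduction

An *exact $f$-failure distance oracle* for a graph $G$ receives vertices $s,t$ and a set $F$ of at most $f$ failed vertices or edges. It returns the distance from $s$ to $t$ in $G-F$. Throughout, $f$ is a constant.

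### Previous results

For weighted directed graphs and one failure, Demetrescu, Thorup, Chowdhury and Ramachandran [5] obtained space $O(n^2\log n)$ and query time $O(1)$. For two failures, Duan and Pettie [8] obtained space $O(n^2\log^3 n)$ and query time $O(\log n)$. Enumerating the remaining failures gives space $\tilde O(n^f)$ for $f$ vertex failures. Duan and Pettie concluded that going beyond two failures would require a fundamentally different approach.

Duan and Ren [9] found such an approach for **edge failures in undirected graphs**, with space $O(n^4)$ and query time $O(1)$. In the same setting, with polynomially bounded integer weights, Dey and Gupta [6] obtained space $\tilde O(n^2)$ and polylogarithmic query time.

These two results rest on the restoration lemma of Afek et al. [1]: a shortest path after $f$ edge failures consists of at most $f+1$ original shortest paths and $f$ edges. The lemma is false for vertex failures, and hence for directed graphs. For example, join one extra vertex to every vertex of a long path by very light edges, and let the extra vertex fail.

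The other results for directed graphs or vertex failures give up speed, exactness or space:

- The exact oracles of [3, 14, 17] take at least linear time in $n$ per failure set.
- The multiple-vertex-failure oracles of Duan, Gu and Ren [7] and of Long [15] are approximate and undirected.
- Harada and Terao [13] recently gave an $O(n^{f+2})$-time construction for all pairs and $f\ge2$ directed edge failures. Its size also has an exponent that grows with $f$.

To my knowledge, it has remained open whether directed graphs or vertex failures admit an exact oracle with sublinear query time and space $O(n^c)$, for $c$ independent of $f$.

### New results

**Theorem 1.** Fix $f\ge2$ and $\varepsilon>0$. Every directed or undirected $n$-vertex graph with nonnegative edge weights has an exact distance oracle for $f$ vertex or edge failures with
$$\text{space } O\big(n^{4-\frac{4}{f+2}+\varepsilon}\big)\qquad\text{and worst-case query time } O(1).$$
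It can be built in expected polynomial time, and its answers are always correct.

Space is measured in words. A path length occupies one word, and lengths can be added and compared in constant time.

Theorem 1 answers the question above. It improves the $\tilde O(n^f)$ bound by a polynomial factor for every $f\ge4$. It also uses less space than the constant-time oracle of [9] in that oracle's own setting.

**Theorem 2 (restoration in directed graphs).** Fix $f\ge1$ and $\varepsilon>0$. In every graph as above, one can choose $O(n^\varepsilon)$ paths for each ordered pair of vertices so that the following holds. Whenever $|F|\le f$ and $t$ is reachable from $s$ in $G-F$, some shortest $s$–$t$ path in $G-F$ is a concatenation of $O(1)$ chosen paths.

The chosen paths form a fault-tolerant exact hopset with constant hopbound, in which a shortcut fails when its path does. The total size $O(n^{2+\varepsilon})$ is optimal up to the factor $n^\varepsilon$, as the complete unit-weight digraph shows.

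The hidden constants depend only on $f$ and $\varepsilon$, but they come from repeated use of Ramsey's theorem and are very large. I do not obtain near-quadratic space for the oracle itself, and for $f=3$ the space bound $\tilde O(n^3)$ remains smaller than mine.

### Ideas used

The starting point is the work of Gupta, Kosowski and Viennot [12] on exact hopsets as distance oracles. Extending a rounding method of [2], they give the vertices random priorities. Overlapping shortest paths then agree on the extreme vertex of their overlap, and each path can list few candidates for that vertex: its prefix and suffix extrema. Random priorities also appear in the single-failure oracle of Bernstein and Karger [4].

I apply this idea to paths that overlap at an *unknown failure*. Combined with heavy-path decomposition [16], it lets many vertex pairs independently name the same subpath through the failure (Section 3). Shrinking these subpaths proves Theorem 2 (Section 4). Section 5 turns the hopset into an oracle, using Duan and Ren's idea [9] of storing a failure set that maximizes the distance.

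## 2. Conventions

Assume that the input graph is simple and that $n$ is large. Call its vertices *terminals*. Subdivide every edge by a new vertex, so that all failures become vertex failures. If the graph is undirected, then replace each resulting edge by two opposite arcs. Add one isolated dummy vertex, used to pad failure sets to $f$-tuples.

From now on $G=(V,E)$ is this graph. We have $|V|\le n^2+1$. Each subdivision vertex has exactly two neighbors, both terminals. Paths are simple, so they have at most $3n$ vertices. We write $|P|$ for the number of vertices of a path $P$, and $P[x,y]$ for its subpath from $x$ to $y$.

Add $2^i\delta$ to the weight of the $i$-th arc, where $\delta>0$ is infinitesimal, and let $\ell$ denote the perturbed length. Distinct paths with the same endpoints now have distinct lengths. Let $\pi_H(u,v)$ be the unique shortest path in a subgraph $H$. Let $d_F(u,v)$ be the *unperturbed* distance in $G-F$, which is $\infty$ if $u$ or $v$ is in $F$. The oracle stores only unperturbed lengths.

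A *replacement path* is a path $\pi_{G-F}(u,v)$ with $u,v\in V$ and $|F|\le f$. Subpaths of replacement paths are replacement paths. There are at most $|V|^{f+2}$ replacement paths.

Fix a small constant $\gamma>0$ and put $\lambda=\lceil n^\gamma\rceil$. Fix an integer $L=O(f/\gamma)$ with $\lambda^L\ge |V|^{f+2}$. Constants may depend on $f$ and $\gamma$, except that the constant in an exponent $O(\gamma)$ depends only on $f$. At the end we choose $\gamma$ so that these exponents are at most $\varepsilon$.

Ramsey's theorem says that, for all $c$ and $m$, every $c$-coloring of the pairs of a sufficiently large set has a monochromatic subset of size $m$. By *passing to a large subset* we mean that the subset has any prescribed constant size, provided the original size is a sufficiently large constant. This can be repeated any constant number of times.

## 3. Agreeing on a subpath through a failure

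A *height function* is a map $h:V\to\{0,\dots,L\}$. A vertex in a sequence is a *record* if no earlier vertex has greater height.

**Lemma 3.** For every family of polynomially many paths, there is a height function under which every subpath of every member, read in either direction, has $O(\lambda\log n)$ records.

*Proof.* Choose heights independently, with $\Pr[h(x)\ge i]=\lambda^{-i}$ for $0\le i\le L$. Fix a subpath and a direction.

If there are at least $t$ records of height $i<L$, then the first $t$ vertices of height at least $i$ all have height exactly $i$. This has probability at most $(1-1/\lambda)^t$. The probability that at least $t$ vertices have height $L$ is at most $(3n\lambda^{-L})^t/t!\le1/t!$. Take $t$ to be a sufficiently large multiple of $\lambda\log n$ and apply a union bound. ∎

Let $R=\pi_H(u,v)$. The shortest paths into $v$ in $H$ form a tree rooted at $v$. For each non-leaf of this tree, call one child with a largest subtree *heavy*, using a rule that depends only on $H$ and $v$.

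The *marks* of $R$ are $u$ and the vertices that $R$ enters from a non-heavy child. The subtree size at least doubles at each such step, so there are $O(\log n)$ marks. Define
$$\mathrm{In}(H,u,v)=\bigcup_{z\text{ a mark of }R}\{\text{records of }R[z,v],\text{ read from }z\}.$$
Define $\mathrm{Out}(H,u,v)$ symmetrically, using the tree of shortest paths out of $u$ and reading $R$ backwards. If $h$ satisfies Lemma 3 for $R$, both sets have size $O(\lambda\log^2n)$.

**Lemma 4 (agreement).** Fix a subgraph $H$, a height function and a vertex $e$. Let $W$ be a linearly ordered set of terminals such that $e\in\pi_H(u,v)$ for all $u<v$ in $W$. After passing to a large subset of $W$, there are vertices $\alpha,\beta$ such that, for all $u<v$ in $W$:

- $\alpha\in\mathrm{In}(H,u,v)$ and $\beta\in\mathrm{Out}(H,u,v)$;
- $\alpha,e,\beta$ occur in this order on $\pi_H(u,v)$, possibly coinciding.

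*Proof.* We find $\alpha$. The symmetric argument, applied to the resulting subset, gives $\beta$.

Discard the last element of $W$, so that $A_u=\pi_H(u,e)$ exists for every $u\in W$. It is a prefix of $\pi_H(u,v)$ for every $v>u$. By uniqueness of shortest paths, $A_u$ and $A_{u'}$ intersect exactly in a common suffix. Let $z(u,u')$ be its first vertex.

Color $\{u,u'\}$ by the maximum height on this suffix, and pass to a large subset in which every pair has the same color $i$. For each pair, the last vertex of height $i$ on $A_u$ lies in the common suffix, so it is also the last vertex of height $i$ on $A_{u'}$. It is therefore the same vertex $\alpha$ for all $u$. Since $\alpha$ has maximum height on each common suffix, it is a record when read from any $z(u,u')$.

Take $u<u'<v$ and let $z=z(u,u')$. Either $z\in\{u,u'\}$, or the paths $\pi_H(u,v)$ and $\pi_H(u',v)$ enter $z$ from different children in the tree rooted at $v$. In both cases $z$ is a mark of at least one of the two paths. Hence
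$$\alpha\in\mathrm{In}(H,u,v)\cup\mathrm{In}(H,u',v).$$

Now color each pair $u<v$ according to whether $\alpha\in\mathrm{In}(H,u,v)$. No three elements have all their pairs colored "no". So Ramsey's theorem gives a large subset in which all pairs are colored "yes". ∎

## 4. The fault-tolerant hopset

### 4.1 Construction

By a fixed rule, cut each path $I$ into at most $\lambda$ vertex-disjoint subpaths, each with at most $\lceil |I|/\lambda\rceil$ vertices. These are the *blocks* of $I$.

A *state* is a sequence $\sigma=(I_1,\dots,I_k)$ of $k\le f$ paths. Each $I_i$ is a guess for the location of one failure. A path is *$\sigma$-admissible* if, for each $i$, it meets at most one block of $I_i$, and it avoids $I_i$ when $|I_i|=1$. Let $R_\sigma(u,v)$ be the shortest $\sigma$-admissible $u$–$v$ path, if one exists. It can be computed by trying all choices of blocks.

For an ordered pair of terminals $(u,v)$, we allow three kinds of move from $\sigma$.

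- **Free move.** Choose $i$ such that $R_\sigma(u,v)$ meets $I_i$, and replace $I_i$ by the block that it meets.
- **Paid move.** Choose $i$ with $|I_i|>1$, and replace $I_i$ by any of its blocks.
- **Extension**, allowed if $k<f$. Choose a block $B_i$ of each $I_i$ such that $R=\pi_H(u,v)$ exists in $H=G-\bigcup_iB_i$. Choose $\alpha\in\mathrm{In}(H,u,v)$ and $\beta\in\mathrm{Out}(H,u,v)$, with $\alpha$ no later than $\beta$ on $R$. Append $R[\alpha,\beta]$ to $\sigma$, leaving $I_1,\dots,I_k$ unchanged.

A state is *reachable for $(u,v)$* if it arises from the empty state by a sequence of moves of which at most $f(f+1)$ are paid.

Extensions from states of length $k$ use a height function $h_k$. The reachable states of length $k$ depend only on $h_0,\dots,h_{k-1}$. We can therefore choose $h_0,h_1,\dots$ in turn. For $h_k$, apply Lemma 3 to all paths $R$ that arise, for any pair, in extensions from reachable states of length $k$. The count below shows inductively that there are polynomially many.

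Define
$$\mathcal D(u,v)=\{R_\sigma(u,v):\ \sigma\text{ is reachable for }(u,v),\ R_\sigma(u,v)\text{ is a replacement path}\}.$$
In particular, $\mathcal D(u,u)$ contains the one-vertex path. Let $\mathcal D$ be the union of these sets.

**Size.** A path becomes a single vertex after it is replaced by a block at most $L$ times. So every sequence of moves has length at most $f+fL$. A free move has at most $f$ choices, a paid move at most $f\lambda$, and an extension $O(\lambda^{f+2}\log^4n)$. There are at most $f(f+1)$ paid moves and $f$ extensions. Hence
$$|\mathcal D(u,v)|=O\big(\lambda^{f(f+1)+f(f+2)}\log^{4f}n\big)\le n^{O(\gamma)}.$$

### 4.2 The covering property

**Proposition 5.** There is a constant $K$ such that, among any $K$ distinct terminals on a replacement path $Q$, there are two, $u$ before $v$, with $Q[u,v]\in\mathcal D$.

*Proof.* Let $Q$ be a shortest path in $G-F$. Let $W$ be a set of $K$ terminals on $Q$, ordered along $Q$, and suppose that $Q[u,v]\notin\mathcal D$ for all $u<v$ in $W$.

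Starting from the empty state, we repeatedly shrink $W$ and update a state $\sigma=(I_1,\dots,I_k)$. We maintain three invariants.

1. The state $\sigma$ is reachable for every pair $u<v$ in $W$.
2. There are distinct $e_1,\dots,e_k\in F$ with $e_i\in I_i$.
3. We have $\ell(I_i)<\ell(Q[u,v])$ for every $i$ and all $u<v$ in $W$.

The limit on paid moves in invariant 1 is verified at the end of the proof.

Let $B_i$ be the block of $I_i$ that contains $e_i$, and let $Q_W=Q[\min W,\max W]$. A *piece* of $I_i$ is a maximal subpath of $I_i$ that avoids $F$. Each $I_i$ has at most $f+1$ pieces. A piece $P$ of $I_i$ is *live* if it meets $Q_W$, and *dirty* if $P\setminus B_i$ meets $Q_W$.

We use the following observation.

> (∗) Let $y,y'$ lie both on $Q$ and on one piece $P$. If $y\le u<v\le y'$ along $Q$ for some $u,v\in W$, then $y'$ precedes $y$ on $P$.

Otherwise $P[y,y']$ avoids $F$ and, by invariant 3, is shorter than $Q[y,y']$. This is impossible because $Q$ is shortest in $G-F$.

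Each step of the process falls into one of two cases.

**Case 1: some piece $P$ of some $I_i$ is dirty.** Split $W$ into three consecutive parts $W_1,W_2,W_3$ of nearly equal size.

*(a) Both $Q_{W_1}$ and $Q_{W_3}$ meet $P\cap B_i$,* say at $y_1$ and $y_3$. By (∗), every vertex of $P\cap Q_{W_2}$ lies between $y_3$ and $y_1$ on $P$, and hence in $B_i$. Replace $W$ by $W_2$. The state is unchanged, and the number of dirty pieces decreases.

*(b) For some $j\in\{1,3\}$, the path $Q_{W_j}$ misses $P\cap B_i$.* Replace $W$ by $W_j$, and replace $I_i$ by $B_i$ using a paid move. This is allowed because $I_i\ne B_i$ implies $|I_i|>1$. The pieces of $B_i$ are the nonempty intersections of the old pieces with $B_i$. The piece $P$ was live and leaves no live piece behind. So the number of live pieces of $I_i$ decreases.

**Case 2: no piece is dirty.** Since $Q$ avoids $F$, we have $Q_W\cap I_i\subseteq B_i$ for every $i$. Also, if $|I_i|=1$ then $I_i=\{e_i\}$, which $Q$ avoids. Thus $Q[u,v]$ is $\sigma$-admissible for all $u<v$ in $W$. It is a replacement path outside $\mathcal D$, so invariant 1 gives
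$$\ell(R_\sigma(u,v))<\ell(Q[u,v]).$$

Color $u<v$ by the least $i$ such that $R_\sigma(u,v)$ meets $B_i$, or by $0$ if there is no such $i$. Pass to a large monochromatic subset.

*(a) The color is $i\ge1$.* Replacing $I_i$ by $B_i$ is a free move for every remaining pair. Make this move.

*(b) The color is $0$.* Let $H=G-\bigcup_iB_i$. Every $R_\sigma(u,v)$ lies in $H$, so $\pi_H(u,v)$ is strictly shorter than $Q[u,v]$. It therefore contains a vertex of $F$. This vertex is none of $e_1,\dots,e_k$, since those are absent from $H$. In particular, $k<f$.

By Ramsey's theorem, pass to a large subset in which all the paths $\pi_H(u,v)$ contain the same $e\in F$. Apply Lemma 4 with the height function $h_k$. Appending $I_{k+1}=\pi_H(\alpha,\beta)$ is then a legal extension for every remaining pair. Make this move and set $e_{k+1}=e$. Invariant 3 holds because $I_{k+1}$ is a subpath of every $\pi_H(u,v)$.

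**Counting steps.** The number of live pieces of $I_i$ is initially at most $f+1$. It never increases, and it decreases at every paid move on $I_i$. So at most $f(f+1)$ moves are paid, as invariant 1 requires.

There are at most $f+fL$ moves in total. Only steps of type 1(a) make no move, and at most $f(f+1)$ of them can occur consecutively. The number of steps is therefore bounded by a constant independent of $K$.

On the other hand, another step is always possible while $W$ is large, and each step passes to a large subset. For a sufficiently large constant $K$, the process exceeds this bound, a contradiction. ∎

**Proof of Theorem 2.** Choose the paths of $\mathcal D$ together with the input edges. Write $Q=\pi_{G-F}(s,t)$ as a concatenation of as few chosen paths as possible, with breakpoints $w_0,\dots,w_p$. If $p\ge2K-2$, Proposition 5 applied to $w_0,w_2,\dots,w_{2K-2}$ gives a concatenation with fewer paths. Hence $p<2K-2$. ∎

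The oracle uses the following form of Proposition 5.

**Corollary 6.** Every sufficiently long sequence of terminals that is weakly monotone along a replacement path $Q$ has a large subsequence in which the subpath of $Q$ between any two terms belongs to $\mathcal D$.

*Proof.* Color each pair of indices according to whether its subpath belongs to $\mathcal D$. One-vertex paths belong to $\mathcal D$. So $K$ indices with all pairs colored "no" would give $K$ distinct terminals, contradicting Proposition 5. Apply Ramsey's theorem. ∎

## 5. The oracle

Theorem 2 does not say how to find the breakpoints. The query algorithm will repeatedly find vertices of the unknown shortest path. Corollary 6 lets it refer to a long stretch of that path by its two endpoints alone.

### 5.1 Patterns

The *pattern* of a vertex in a list of paths is the set of listed paths that contain it. We use two standard facts (see [18]):

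- the dual of a set system of VC-dimension $d$ has VC-dimension less than $2^{d+1}$;
- a set system of VC-dimension $d$ on $m$ points has at most $(m+1)^d$ sets.

**Lemma 7.** A list of $m$ replacement paths has $O(m^{62})$ distinct patterns.

*Proof.* Choose a defining failure set for each path, and let $Z$ be their union, so that $|Z|\le fm$. Removing $Z$ cuts the paths into at most $m(fm+1)$ fragments. Each fragment is a shortest path in $G-Z$.

Unique shortest paths have bounded VC-dimension [11]. For completeness, we show that it is at most 4. Suppose five vertices are shattered, and name them $x_1,\dots,x_5$ in their order on a shortest path containing all five. A shortest path that contains $x_1,x_3,x_5$ but neither $x_2$ nor $x_4$ must visit them in the order $x_5,x_3,x_1$. Thus the shortest paths from $x_1$ to $x_5$ and from $x_5$ to $x_1$ both contain $x_3$. So no shortest path contains $x_1$ and $x_5$ without $x_3$, a contradiction.

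By the two facts, the fragments have $O(m^{62})$ patterns. Outside $Z$, a vertex's pattern in the fragments determines its pattern in the list. The vertices of $Z$ add at most $fm$ patterns. ∎

### 5.2 Guards

For a replacement path $C$, let $\mathrm{Ext}(C)$ be the list of all replacement paths with prefix $C$, in lexicographic order of their vertex sequences. It has at most $\lambda^L$ members. If $C'$ extends $C$, then $\mathrm{Ext}(C')$ is a contiguous sublist of $\mathrm{Ext}(C)$.

For each $0\le j<L$, cut $\mathrm{Ext}(C)$ into consecutive groups of $\lambda^j$ members, starting from the front; the last group may be smaller. Keep the first $\lambda$ groups, or all of them if there are fewer. Do the same starting from the back. The longest common prefix of a kept group is a *forward guard* of $C$. There are at most $2L\lambda$ forward guards, and each is a replacement path.

For $P\in\mathrm{Ext}(C)$, let $\varphi(P,C)$ be the least $j\ge0$ such that $P$ is among the first $\lambda^{j+1}$ or the last $\lambda^{j+1}$ members of $\mathrm{Ext}(C)$. Then $0\le\varphi(P,C)<L$. Extending $C$ along $P$ cannot increase this value.

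**Lemma 8.** For every $P\in\mathrm{Ext}(C)$, some forward guard $\Gamma$ of $C$ is a prefix of $P$ and has the following property. Every prefix $C'$ of $P$ that strictly extends $\Gamma$ satisfies $\varphi(P,C')<\varphi(P,C)$.

*Proof.* Let $j=\varphi(P,C)$. Then $P$ lies in a kept group of at most $\lambda^j$ members. Let $\Gamma$ be the guard of this group. If $j=0$, then $\Gamma=P$ and there is nothing to prove.

Otherwise, the interval $\mathrm{Ext}(C')$ contains $P$ but does not contain the whole group. One of its ends therefore lies in the group. So $P$ is among its first $\lambda^j$ or last $\lambda^j$ members, and $\varphi(P,C')\le j-1$. ∎

Define *backward guards* and $\psi(P,C)$ symmetrically, using suffixes.

For terminals $u,v$, let $\mathcal L(u,v)$ consist of the paths of $\mathcal D(u,v)$ and all their forward and backward guards. This list has $n^{O(\gamma)}$ paths. By Lemma 7, it has $n^{O(\gamma)}$ patterns.

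### 5.3 A sample and some colorings

Let $M=\lceil n^{2/(f+2)}\rceil$. Call a path *long* if it has more than $M$ vertices.

Fix a set $S$ of $O(n\log n/M)$ terminals that meets every long replacement path. A random sample works, because there are polynomially many such paths and each contains at least $M/2$ terminals.

Also fix a constant number of colorings $\chi:V\to\{1,\dots,M\lambda\}$ with the following property.

> (∗∗) For every failure tuple $F$ and every replacement path $P$ avoiding $F$, there is one of these colorings under which none of the first $M$ or last $M$ vertices of $P$ shares a color with a vertex of $F$.

A random coloring fails for a given pair $(F,P)$ with probability at most $2f/\lambda$. There are $n^{O(f)}$ such pairs, so $O(f/\gamma)$ independent colorings suffice.

### 5.4 Stored tables

Given terminals $u,v$ and a partition of $V$ into classes, a *maximizer table* has one entry for each $f$-tuple of classes. The entry stores a tuple $F^*$, with one vertex from each of these classes, that maximizes $d_{F^*}(u,v)$. It also stores that distance.

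Looking up the classes of a failure tuple $F$ returns an $F^*$ with two properties:

- **(M1)** $d_{F^*}(u,v)\ge d_F(u,v)$, because $F$ is itself a candidate.
- **(M2)** If $F^*$ misses $\pi_{G-F}(u,v)$, then $d_{F^*}(u,v)=d_F(u,v)$.

The oracle stores the weighted adjacency matrix, the set $S$ and the colorings. For each list $\mathcal L(u,v)$, it stores a perfect hash table [10] mapping each vertex on a listed path to an identifier of its pattern. All other vertices have the empty pattern. It also stores three families of tables.

- **(T1)** For each pair $(u,v)$ and each coloring $\chi$: the maximizer table for $u,v$ and the color classes.
- **(T2)** For each quadruple of terminals $(u,x,y,v)$ with $u,x\in S$ or $y,v\in S$: the maximizer table for $u,v$ in which a vertex is classified by its two patterns in $\mathcal L(u,x)$ and $\mathcal L(y,v)$.
- **(T3)** For each pair $(u,v)$: a table indexed by $f$-tuples of patterns in $\mathcal L(u,v)$. Such a tuple determines which members of $\mathcal D(u,v)$ avoid the failures. If some member does, and the shortest such member meets $S$, the entry stores one vertex $p\in S$ on it and the lengths of its two parts.

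The hash tables use $n^{3+O(\gamma)}$ words. Families T1, T2 and T3 use
$$n^{2+O(\gamma)}M^f,\qquad n^{4+O(\gamma)}/M^2,\qquad n^{2+O(\gamma)}$$
words, respectively. For $f\ge2$, the total is $n^{4-4/(f+2)+O(\gamma)}$.

All tables can be computed in polynomial time by enumerating failure tuples. The required properties of the random choices can be checked in polynomial time, and we resample if a check fails.

### 5.5 The query algorithm

Return $\infty$ if $s$ or $t$ has failed. Otherwise, return $0$ if $s=t$.

In the remaining case, let $X_0=\{s,t\}$, and let $T$ be a sufficiently large constant. We build an auxiliary weighted digraph $A$ in rounds $r=0,\dots,T-1$. In round $r$, initialize $X_{r+1}=X_r$. Then look up $F$ in every table of T1–T3 whose indexing terminals all belong to $X_r$.

- When a maximizer table for $u,v$ returns $F^*$, add an arc $u\to v$ of weight $d_{F^*}(u,v)$ to $A$. Add to $X_{r+1}$ every terminal in $F^*$ and both neighbors of every subdivision vertex in $F^*$.
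- When a T3 table for $(u,v)$ returns $p$, add $p$ to $X_{r+1}$. Add arcs $u\to p$ and $p\to v$ with the stored lengths.

Finally, add to $A$ every input edge between vertices of $X_T$ for which neither the edge nor an endpoint has failed. Return the distance from $s$ to $t$ in $A$.

Each lookup takes constant time, and $|X_{r+1}|=O(|X_r|^4)$. The query time is therefore constant.

### 5.6 Correctness

Every arc $u\to v$ of $A$ has weight at least $d_F(u,v)$, either by (M1) or because it represents a surviving path. So the answer is at least $d_F(s,t)$. It remains to prove equality when $Q=\pi_{G-F}(s,t)$ exists.

For $u,v\in X_T$, call $Q[u,v]$ *solved* if the distance from $u$ to $v$ in $A$ equals $d_F(u,v)$. The vertices of $X_r$ cut $Q$ into *round-$r$ segments*, and each round refines the previous one.

If every round-$T$ segment lies in a solved segment of some round, then the maximal solved segments concatenate to $Q$, and the answer is correct. Otherwise there is a chain
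$$Q_0\supseteq Q_1\supseteq\dots\supseteq Q_T,\qquad Q_r=Q[u_r,v_r],$$
in which each $Q_r$ is an unsolved round-$r$ segment. We show that this is impossible for large $T$.

First note the following.

> (†) No vertex of a tuple $F^*$ returned in round $r$ is an interior vertex of $Q_{r+1}$.

Indeed, a terminal of $F^*$ belongs to $X_{r+1}$. If a subdivision vertex of $F^*$ were interior to $Q_{r+1}$, both of its neighbors would belong to $X_{r+1}$. Then $Q_{r+1}$ would be a single surviving input edge, which is solved.

**Step 1: in each round, one endpoint moves far.** Fix $r<T$. Choose the coloring given by (∗∗) for $F$ and $Q_r$, and consider its T1 lookup for $(u_r,v_r)$ in round $r$.

Since $Q_r$ is unsolved, (M2) gives a vertex $z\in F^*\cap Q_r$. This vertex shares a color with a vertex of $F$, so it is not among the first $M$ or last $M$ vertices of $Q_r$. By (†), it lies on $Q[u_r,u_{r+1}]$ or on $Q[v_{r+1},v_r]$. One of these two paths is therefore long.

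Assume that $Q[u_r,u_{r+1}]$ is long for at least half of the rounds. The other case is symmetric and uses the T2 tables with $y,v\in S$.

**Step 2: extract a chain described by hopset paths.** Apply Corollary 6 to the vertices $u_r$ of these rounds. We obtain a large sequence $r_0<r_1<\cdots<T$ such that each $Q[u_{r_i},u_{r_{i+1}}]$ is long and belongs to $\mathcal D$.

This path is the shortest member of $\mathcal D(u_{r_i},u_{r_{i+1}})$ that avoids $F$. So the T3 lookup in round $r_{i+1}$ returns a vertex $p_i\in S$ on it, and adds an arc $u_{r_i}\to p_i$ of weight $d_F(u_{r_i},p_i)$.

Put $q_i=v_{r_i}$ and $P_i=Q[p_i,q_i]$. Then
$$Q_{r_{i+1}}\subseteq P_i\subseteq Q_{r_i}.$$
The path $P_i$ is unsolved, since otherwise the new arc would make $Q_{r_i}$ solved. Both endpoints of $P_i$ belong to $X_{r_{i+2}}$. By (†), no vertex of a tuple returned in round $r_{i+2}$ is interior to $P_{i+3}$.

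Keep every third index. Apply Corollary 6 to the remaining $p_i$, then to the remaining $q_i$, and renumber. For large $T$, this gives unsolved paths $P_0\supseteq\dots\supseteq P_{2L}$, with $P_j=Q[p_j,q_j]$ and $p_j\in S$, such that:

- the prefix $C_j=Q[p_0,p_j]$ and the suffix $D_j=Q[q_j,q_0]$ of $P_0$ belong to $\mathcal D$;
- for $j<2L$, the query performs the T2 lookup for $(p_0,p_j,q_j,q_0)$, and the returned tuple $F_j^*$ has no vertex interior to $P_{j+1}$.

**Step 3: a potential decreases along the chain.** Define
$$\Phi_j=\varphi(P_0,C_j)+\psi(P_0,D_j)\in\{0,\dots,2L-2\}.$$
Neither summand increases with $j$.

Fix $j<2L$. Apply Lemma 8 to $P_0$ to get a forward guard $\Gamma$ of $C_j$ and, symmetrically, a backward guard $\Delta$ of $D_j$. Both are subpaths of $Q$, so they avoid $F$. They belong to $\mathcal L(p_0,p_j)$ and $\mathcal L(q_j,q_0)$, respectively. The tuples $F$ and $F_j^*$ have the same patterns in these lists. Hence $F_j^*$ also misses $\Gamma$ and $\Delta$.

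Since $P_0$ is unsolved, (M2) gives a vertex $z\in F_j^*\cap P_0$. It lies outside $\Gamma\cup\Delta$. It is not interior to $P_{j+1}$, so it lies on $C_{j+1}$ or on $D_{j+1}$. Thus $C_{j+1}$ strictly extends $\Gamma$, or $D_{j+1}$ strictly extends $\Delta$. Lemma 8 gives $\Phi_{j+1}<\Phi_j$.

An integer in $\{0,\dots,2L-2\}$ cannot decrease $2L$ times. This contradiction shows that the query returns $d_F(s,t)$. Choosing $\gamma$ sufficiently small completes the proof of Theorem 1. ∎
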